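# Generic convex drums are spectrally rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generic smooth strictly convex plane domain has no nontrivial isospectral deformation, and that its marked length spectrum determines it among all smooth strictly convex domains. We also prove that the Dirichlet spectrum is injective, up to congruence, on a residual set of such domains. We assume no symmetry, no analyticity and no closeness to an ellipse.

## 1. Introduction

A *table* is a bounded plane domain whose boundary is $C^\infty$ and has positive curvature. Up to translation it is given by its support function $h$ on $\mathbb T=\mathbb R/2\pi\mathbb Z$, taken modulo first harmonics. Its radius of curvature is $\rho=h+h''>0$. Let $\mathcal H$ be the space of tables with the $C^\infty$ topology. It is a Baire space.

Kac asked whether the Laplace spectrum determines a plane domain. Sarnak [Sa] conjectured that a smooth plane domain is isolated in its isospectral class, and so has no nontrivial isospectral deformation. Guillemin and Melrose [GM] asked whether a table is determined by its *marked length spectrum*, the maximal lengths of periodic billiard orbits of each rotation number.

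### Previous results

- Ellipses of small eccentricity are spectrally determined (Hezari–Zelditch [HZ]), and almost every ellipse is locally determined (Koval [Ko]). Marvizi and Melrose [MM] found another special family of spectrally isolated tables.
- Generic analytic domains with a reflection symmetry are spectrally determined within that class (Zelditch [Z]).
- Axially symmetric tables near a circle are rigid under symmetric deformations preserving the length spectrum (De Simoi–Kaloshin–Wei [DKW]). So are dihedrally symmetric tables near an ellipse (Fierobe–Kaloshin–Sorrentino [FKS]).
- $C^1$ isospectral deformations preserve Mather's $\beta$-function on a Cantor set. This gives rigidity within a class of analytic tables with two symmetries (Popov–Topalov [PT2]).
- Isospectral sets are compact (Osgood–Phillips–Sarnak [OPS], and Vig [V] for marked lengths). For generic tables, the marked length spectrum determines the Lyapunov exponents of the Aubry–Mather periodic orbits (Huang–Kaloshin–Sorrentino [HKS]).

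The uniqueness and rigidity theorems in this list all concern meagre subsets of $\mathcal H$.

### New results

Fix Dirichlet or Neumann conditions. Following Popov and Topalov [PT1], call a family $\Omega_t$ *weakly isospectral* if, above a fixed threshold, all its spectra lie in one union of intervals $[a_k,b_k]$ with
$$a_k\to\infty,\qquad b_k-a_k\to0,\qquad a_{k+1}-b_k\ge c\,b_k^{-d_0}\qquad(c,d_0>0).$$
Isospectral families are weakly isospectral [PT1, Lemma 2.2].

There is a residual set $\mathcal G\subset\mathcal H$ for which the following three theorems hold.

**Theorem A.** *Let $\Omega_t$, $t\in[0,1]$, be a weakly isospectral family of smooth plane domains, continuous in the $C^\infty$ topology, with $\Omega_0\in\mathcal G$. Then every $\Omega_t$ is congruent to $\Omega_0$.*

**Theorem B.** *Any table with the same marked length spectrum as a table $\Omega\in\mathcal G$ is congruent to $\Omega$.*

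**Theorem C.** *Two tables in $\mathcal G$ with the same Dirichlet spectrum are congruent.*

In Theorems A and B only one of the domains is assumed generic. We make no claim about tables outside $\mathcal G$.

All three theorems rest on one statement about $L_h(\omega)=-\frac12\beta_h(\omega/\pi)$, where $\beta_h$ is Mather's function. Put
$$\mathcal D=\{\omega\in(0,\pi/2):\ |\sin m\omega|\ge\omega^6/m\ \text{ for all } m\ge1\}.$$

**Theorem D.** *For $h$ in a residual subset of $\mathcal H$, any $\tilde h\in\mathcal H$ satisfying one of the following conditions is congruent to $h$:*

*(a) $L_{\tilde h}=L_h$ on $\mathcal D\cap(0,\delta)$ for some $\delta>0$;*

*(b) for each $p\ge1$, $L_{\tilde h}(\pi p/n)=L_h(\pi p/n)$ for all large $n$.*

### Method

A deformation may leave the generic class at once, so we cannot assume that its orbits are nondegenerate or have distinct lengths. We use instead the key idea of [PT1]: a continuously varying quasi-eigenvalue cannot cross a spectral gap. In §3 this yields condition (a) along any continuous weakly isospectral deformation.

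The main new step is in §5. We add to the boundary a tiny ripple of frequency $N$. It affects $L$ near the resonances $\pi p/(N+m)$, and a table with the same $L$ must carry a matching ripple. The dependence on $p$ and $m$ then reveals new invariants of the underlying table. Baire's theorem makes these invariants of a generic table, and §6 shows that they determine it.

We write $\langle f\rangle$ for the mean over $\mathbb T$ and $f[m]=\langle fe^{-imx}\rangle$ for Fourier coefficients.

## 2. The action function

Let $\nu(\psi)=(\cos\psi,\sin\psi)$. The boundary point with outer normal $\nu(\psi)$ is $\gamma(\psi)=h\nu+h'\nu'$, and $\gamma'=\rho\nu'$. Give coordinates $(\varphi,P)$ to the line $z\cdot\nu(\varphi)=P$ with direction $\nu'(\varphi)$. We use the generating function of Bialy and Mironov [BM]:
$$\Gamma_h(\varphi_-,\varphi_+)=h(\psi)\sin\theta,\qquad \varphi_\pm=\psi\pm\theta,\quad 0\le\theta\le\pi .$$
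The line $(\varphi_-,-2\partial_1\Gamma)$ is reflected at $\gamma(\psi)$ into $(\varphi_+,2\partial_2\Gamma)$. Also $\partial_1\partial_2\Gamma=\frac14\rho\sin\theta$.

A *configuration* is a sequence with $0\le\varphi_{j+1}-\varphi_j\le2\pi$. We have $2\Gamma=\gamma(\psi)\cdot(\nu'(\varphi_-)-\nu'(\varphi_+))$. Summing by parts, and up to a bounded error, $2\sum\Gamma(\varphi_j,\varphi_{j+1})$ is at most the length of the corresponding inscribed polygonal line, with equality for billiard orbits. Hence $L_h(\omega)$ is the supremum of the mean of $\Gamma_h$ over configurations with $\varphi_j/j\to2\omega$. In particular $|L_h-L_{\tilde h}|\le\|h-\tilde h\|_\infty$.

By Aubry–Mather theory [Si], $L_h$ is continuous, and $2nL_h(\pi p/n)$ is the maximal length of an orbit of period $n$ and winding number $p$.

Let $u$ be the lift of an orientation-preserving diffeomorphism of $\mathbb T$. Define $\psi(x)$ and $\theta(x)$ by $u(x\pm\omega)=\psi\pm\theta$, and put
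$$F_h(u)=\langle h(\psi)\sin\theta\rangle,$$
$$E_h(u)(x)=\partial_2\Gamma_h\big(u(x-2\omega),u(x)\big)+\partial_1\Gamma_h\big(u(x),u(x+2\omega)\big).$$
Both are linear in $h$, and $E$ is the gradient of $F$.

**Lemma 1.** *Let $T\varphi=u(u^{-1}\varphi+2\omega)$ and $P(\varphi)=-2\partial_1\Gamma(\varphi,T\varphi)$. Then*
$$\Gamma(\varphi_-,\varphi_+)=\frac12\int_{\varphi_-}^{\varphi_+}P+\kappa(\varphi_+)-R,\qquad R=\int_{T^{-1}\varphi_+}^{\varphi_-}\int_{\varphi_+}^{T\varphi_1}\partial_1\partial_2\Gamma\,d\varphi_2\,d\varphi_1\ge0,\tag{1}$$
*where $\kappa$ is periodic, $\kappa'\circ u=E_h(u)$ and $F_h(u)=\omega\langle P\rangle+\langle\kappa\circ u\rangle$. Consequently*
$$|L_h(\omega)-F_h(u)|\le2\pi\|E_h(u)\|_\infty .$$

*Proof.* Define $\kappa$ by (1) at $\varphi_-=T^{-1}\varphi_+$. The two sides of (1) have the same $\varphi_-$-derivative, so they agree. Differentiating the definition gives $\kappa'$, and averaging (1) at $\varphi_\pm=u(x\pm\omega)$ gives $F$. Finally sum (1) along a configuration, noting that $R=0$ when $\varphi_j=u(2j\omega)$. ∎

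Set
$$Sf(x)=\tfrac12\big(f(x+\omega)-f(x-\omega)\big),\qquad b=\rho(\psi)\sin\theta\,(\psi'^2-\theta'^2).$$
Translation invariance gives $\langle u'E\rangle=0$ and $dE\cdot u'=E'$. As in Levi–Moser [LM], it follows that
$$u'\,dE\cdot(u'y)=u'yE'+S(bSy).\tag{2}$$
For a perturbation $\eta$ of $h$ and irrational $\omega/\pi$, let $g=\eta(\psi)\sin\theta$ and
$$r=\sum_{m\ne0}m\cot(m\omega)\,g[m]e^{imx}-\eta(\psi)\psi'\cos\theta-\eta'(\psi)\theta'\sin\theta .$$
We use this only for Diophantine $\omega$, or as a formal series in $\omega$. Direct substitution gives $u'E_\eta(u)=Sr$.

If $S(bSy+r)=0$, then $bSy+r$ is the constant $\langle r/b\rangle/\langle1/b\rangle$. Therefore
$$\langle ySr\rangle=\langle b(Sy)^2\rangle=Q,\qquad Q:=\langle r^2/b\rangle-\frac{\langle r/b\rangle^2}{\langle1/b\rangle}.\tag{3}$$

## 3. Continuous quasimodes

We use Lazutkin's theorem in the following form [La, Pö].

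> For each compact $\mathcal K\subset\mathcal H$ there is $\delta>0$ such that, for $h\in\mathcal K$ and $\omega\in\mathcal D\cap(0,\delta)$, the equation $E_h(u)=0$ has a smooth solution with $u'>0$ and $u(0)=0$. It depends continuously on $h$ in $C^\infty$.

The exponent $6$ in $\mathcal D$ is immaterial here. Lazutkin's coordinates make the billiard map integrable up to $O(\omega^k)$ for any $k$, uniformly on $\mathcal K$, while the KAM smallness condition is a fixed power of the Diophantine constant. Continuity follows from the KAM bounds and the uniqueness of the invariant curve.

**Proposition 2.** *Along a continuous weakly isospectral family of tables $h_t$, $t\in[0,1]$, the value $L_{h_t}(\omega)$ is constant for every sufficiently small $\omega\in\mathcal D$.*

For $C^1$ families and another Cantor set, this is in [PT2].

*Proof.* **Construction.** Fix $\omega$. Take $u$ as above and $P$ as in Lemma 1, and write $\bar P=\langle P\rangle$. Then $\kappa=L-\omega\bar P$ is constant. Fix an integer $K>2d_0+7$.

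Let $m\in\mathbb Z$. Let $\operatorname{Re}\lambda$ be large, with $|\operatorname{Im}\lambda|\le1$ and $\sigma=m-\lambda\bar P$ bounded. Put
$$w(z)=\int_0^{2\pi}\exp\Big(i\lambda\Phi(z,u(\xi))+i\sigma\xi+\sum_{j=0}^K\lambda^{-j}f_j(\xi,\sigma)\Big)d\xi,\qquad \Phi(z,\varphi)=z\cdot\nu'(\varphi)+\int_0^\varphi P,$$
with periodic $f_j$ to be chosen. The integrand is periodic, and $(\Delta+\lambda^2)w=0$.

At $z=\gamma(\psi(x))$, the stationary points correspond to the lines $(\varphi,P(\varphi))$ through $z$. There are exactly two, $\xi=x\pm\omega$. Their critical values satisfy $\Phi_+-\Phi_-=-2\kappa$. Differentiating $\gamma(\psi)\cdot\nu(\psi\pm\theta)=P(\psi\pm\theta)$ shows that the second derivatives of the phase are $\pm D_\pm$, where
$$D_\pm=\rho(\psi)\sin\theta\;\psi'\,u'(x\pm\omega)>0 .$$
By stationary phase, up to $O(|\lambda|^{-K-1})$,
$$w=\sqrt{\frac{2\pi}\lambda}\sum_\pm D_\pm^{-1/2}\exp\Big(i\lambda\Phi_\pm+i\sigma(x\pm\omega)\pm\frac{i\pi}4+\sum_{j=0}^K\lambda^{-j}\big(f_j(x\pm\omega,\sigma)+c_j^\pm\big)\Big).$$
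Each derivative of the remainder costs one power of $|\lambda|$. Here $c_0^\pm=0$, and $c_j^\pm(x,\sigma)$ is a polynomial in $\sigma$ involving only $f_0,\dots,f_{j-1}$. The polynomial $c_1^\pm$ is quadratic, with leading term $\mp i\sigma^2/(2D_\pm)$.

Take $f_0=\frac12\log u'$. Since $\omega$ is Diophantine, we can choose mean-zero $f_1,\dots,f_K$ successively so that
$$2Sf_j+c_j^+-c_j^-=2i\Theta_j(\sigma)$$
is independent of $x$. The polynomials $\Theta_j$ depend continuously on $t$. The polynomial $\Theta_1$ is quadratic, with leading coefficient $-\frac14\langle1/D_++1/D_-\rangle\ne0$.

The two boundary terms cancel if, for some $k\in\mathbb Z$,
$$\lambda L=m\omega+\pi\big(k-\tfrac14\big)+\sum_{j=1}^K\lambda^{-j}\Theta_j(m-\lambda\bar P).\tag{4}$$
Their normal derivatives then add, and have size $|\lambda|^{1/2}$.

Subtract from $w$ an extension of its boundary value. This gives $w_1$ in the Dirichlet domain with $\|(\Delta+\lambda^2)w_1\|=O(|\lambda|^{3-K})$. The trace theorem and the $H^2$ estimate give $\|w_1\|\gtrsim|\lambda|^{-3/2}$. Hence, uniformly in $t$,
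$$\operatorname{dist}(\lambda^2,\operatorname{Spec}\Omega_t)=O(|\lambda|^{7-K}).\tag{5}$$
For Neumann conditions, apply the construction to the normal derivative. This inserts the factors $\mp i\lambda\sin\theta$ and replaces $k-\frac14$ by $k+\frac14$. The trace of $w$ then has size $|\lambda|^{-1/2}$, and (5) follows in the same way.

**Trapping.** Suppose that $(L_t,\bar P_t)$ is not constant. Let $[0,s]$ be the maximal initial interval on which it is constant. For large $\Lambda$, let $t_\Lambda>s$ be the first time at which
$$|L_t-L_s|+|\bar P_t-\bar P_s|=1/\Lambda .$$
Then $t_\Lambda\to s$. Choose integers $m,k$ with $m=\Lambda\bar P_s+O(1)$ and $m\omega+\pi k=\Lambda L_s+O(1)$. By the contraction principle, (4) has a continuous solution $\lambda(t)=(m\omega+\pi(k-\frac14))/L_t+O(1/\Lambda)$ on $[s,t_\Lambda]$. Both $\lambda(t)-\Lambda$ and $\sigma$ stay bounded.

The gaps between the spectral intervals near $\Lambda^2$ are $\gtrsim\Lambda^{-2d_0}$. By (5), $\lambda(t)^2$ cannot cross any of them. The intervals have length $o(1)$, so $\lambda(t_\Lambda)-\lambda(s)=o(1/\Lambda)$.

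Put $\sigma=m-\lambda(s)\bar P_s$ and $\zeta=\Lambda(\bar P_{t_\Lambda}-\bar P_s)$. Subtracting (4) at the two times gives
$$\Lambda^2(L_{t_\Lambda}-L_s)=\Theta_{1,s}(\sigma-\zeta)-\Theta_{1,s}(\sigma)+o(1).\tag{6}$$
The right side is bounded, so $|\zeta|\to1$.

Now increase $k$ or $m$ by one. This changes $\sigma$ by $-\pi\bar P_s/L_s+o(1)$ or by $1-\omega\bar P_s/L_s+o(1)$, and these limits are not both zero. The left side of (6) does not change. This contradicts the fact that $\Theta_{1,s}$ has degree exactly two. ∎

## 4. The expansion at the boundary

We solve $E_h(u)=0$ in formal power series. Regard $v=\omega\psi'(x)$ as a function of $\psi$. Then, with means taken in $\psi$,
$$\theta=\tanh(v\partial_\psi)\psi,\qquad F/\omega=\langle h\sin\theta/v\rangle,\qquad 1/\omega=\langle1/v\rangle .$$
With $Y=v^2$, expansion gives
$$\frac{\sin\theta}v=1+(1+\partial_\psi^2)\Big(-\frac Y6+\frac{8YY''-2Y'^2+Y^2}{120}\Big)+O(v^6).$$
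The *weight* of a differential monomial is its total number of derivatives. The part of $\sin\theta/v$ of degree $2k$ has weight at most $2k$.

We seek critical points of $\langle(h\sin\theta-\tau^3/3)/v\rangle$, where $\tau$ is a formal parameter. In the Euler–Lagrange equation, substitute $h''=\rho-h$ repeatedly. The remaining terms in $h$ and $h'$ vanish, because $F_h\equiv0$ for $h=\cos$ and $h=\sin$. The equation becomes
$$\rho v^3-\frac{v^3}{20}\big(8\rho Y''+8(\rho Y)''+4(\rho Y')'+2\rho Y\big)+\dots=\tau^3 .$$
Its term of degree $2k+1$ in $v$ is linear in $\rho$ and has weight at most $2k-2$. Solving recursively,
$$v=\tau\rho^{-1/3}\Big(1+\sum_{j\ge1}\tau^{2j}V_j\Big),\qquad V_1=\frac{4q''+q}{30},\qquad q=\rho^{-2/3}.$$
Each $V_j$ is a polynomial in $\rho^{\pm1/3},\rho',\rho'',\dots$ of weight at most $2j$. Define the Marvizi–Melrose invariants $I_j$ by
$$1/\omega=\langle1/v\rangle=\tau^{-1}\sum_{j\ge0}I_j\tau^{2j}.$$

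Now define $x$ by $dx=\omega\,d\psi/v$ and $x(0)=0$, and set $u=\operatorname{sech}(\omega\partial_x)\psi$. Variations of $u$ preserve $\langle1/v\rangle$, so $u=\sum\omega^{2j}u_j(x)$ solves $E_h(u)=0$ formally. Its leading term is Lazutkin's parametrization, with
$$a:=u_0'=I_0\,\rho(u_0)^{-1/3}.$$
Write $\psi(x)=u_0\big(x+\omega^2\alpha(x)+O(\omega^4)\big)$. The relation $\psi'=v/\omega$ gives
$$\alpha'=I_0^2\,V_1\circ u_0+I_0I_1=\tfrac1{30}W(a)+I_0I_1,\qquad W(a):=8a''/a+a^2.\tag{7}$$

Lemma 1, applied to truncations of $u$, shows that $L_h$ has the formal critical value $\sum\ell_k\omega^{2k+1}$ as its asymptotic expansion at $0$. Criticality of $v$ gives $d(L/\omega)=\frac13\tau^3\,d(1/\omega)$. Hence $\ell_0=\langle h\rangle$, $\ell_1=-I_0^3/6$, and for $j\ge1$
$$\ell_{j+1}=-\frac{I_0^{2j+2}}{2j+2}\,I_j+\text{a polynomial in }I_0,\dots,I_{j-1}.\tag{8}$$
So the values of $L_h$ on any set accumulating at $0$ determine all $I_j$.

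The next lemma is a quantitative form of Vig's compactness theorem [V]. We include a short proof.

**Lemma 3.** *On any set where $I_0$ and $I_1$ are bounded, $\rho$ and $1/\rho$ are uniformly bounded, and for $j\ge2$*
$$|I_j|\lesssim\|\rho\|_{H^j}^2\lesssim1+|I_j| .$$

*Proof.* With $f=\rho^{-1/6}$ we have $I_0=\langle f^{-2}\rangle$ and $-30I_1=\langle32f'^2+f^2\rangle$. By Cauchy–Schwarz, $\log f$ has bounded variation. So $\rho^{\pm1}$ and $\|\rho\|_{H^1}$ are bounded.

Integrate by parts so that the integrand of $I_j$ has no derivative of order above $j$. It is then $c_j(\rho)(\rho^{(j)})^2$ plus other monomials of weight at most $2j$. With $Z=\|\rho\|_{H^j}$, interpolation gives
$$\|\rho^{(s)}\|_2\lesssim Z^{\frac{s-1}{j-1}}\quad(1\le s\le j),\qquad \|\rho^{(s)}\|_\infty\lesssim Z^{\frac{s-1/2}{j-1}}\quad(1\le s<j).$$
Estimate the two highest factors of a monomial in $L^2$ and the rest in $L^\infty$. The other monomials then contribute $O(Z^{2-1/(2j-2)})$. It remains to show that $c_j(\rho)\neq0$ for every $\rho>0$.

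Differentiate twice at the circle of radius $\rho$ in the direction $\eta=\cos m\psi$. By (2) and (3), the second derivative of the formal series $L$ is
$$Q=\frac{(m\cot m\omega\,\sin\omega-\cos\omega)^2}{2\rho\sin\omega}.$$
Its coefficient of $\omega^{2j+3}$ has degree exactly $2j+4$ in $m$, because $1-z\cot z=z^2/3+z^4/45+\cdots$ has positive coefficients. The first derivatives of the $I_i$ vanish. The second derivative of $I_i$ has degree at most $2i+4$ in $m$, and for $i=j$ its top coefficient is $c_j(\rho)$. By (8), $c_j(\rho)\ne0$. ∎

Lemma 3 and the Arzelà–Ascoli theorem give the following.

**Openness principle.** Let $\sim$ be a closed relation on $\mathcal H$ that implies equality of all $I_j$, and let $\mathsf d$ be a continuous function on $\mathcal H\times\mathcal H$. Then $\{h:\mathsf d(h,\tilde h)<\epsilon\text{ for all }\tilde h\sim h\}$ is open.

## 5. New invariants from a high-frequency ripple

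Define
$$J_{k,m}(h)=\text{the coefficient of }t^k\text{ in }\big|e^{it\alpha}[m]\big|^2\qquad(t\in\mathbb R).$$
By (7), $J_{k,m}$ is continuous for the $C^4$ norm of $h$.

Fix $k\ge1$ and $m\in\mathbb Z$, and put $d=k+1$. Choose $d$ odd primes larger than $|2m-1|$, and let $p_0$ be the largest. Let $h\sim\tilde h$ be one of these relations:

- **(a)** $L_h=L_{\tilde h}$ on $\mathcal D\cap(0,\delta)$, for a fixed $\delta$;
- **(b)** $L_h(\pi p/n)=L_{\tilde h}(\pi p/n)$ for $p\le p_0$ and $n\ge n_0$, for a fixed $n_0>2p_0$.

Both are closed, and both imply equality of all $I_j$.

**Proposition 4.** *Let $h\in\mathcal H$, and let the integer $A$ be large in terms of $k$. Put*
$$h_N=h+2N^{-A}\Big(\frac{\cos Nx}{a(x)}\Big)\circ u_0^{-1},$$
*where $N\to\infty$ through integers with $2N+1=1\cdot3\cdot5\cdots(2l+1)$. If $\tilde h_N\sim h_N$, then $J_{k,m}(\tilde h_N)\to J_{k,m}(h)$.*

*Proof.* Implied constants may depend on $h,A,k,m$, but not on $N,n,\omega$. In $N^C$, the exponent $C$ is always an absolute constant. We write $f=O_X(B)$ if $\|f^{(s)}\|_\infty\lesssim_sBX^s$ for all $s\ge0$. Set
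$$M=N^{3/4},\qquad \varepsilon=M^{1-A},\qquad K=5A .$$
Since $\varepsilon^{3/2}=N^{-9(A-1)/8}$, we can take $A$ so large that
$$N^C\varepsilon^{3/2}\le N^{-A-d-1}\tag{9}$$
for the finitely many $C$ that occur below.

### Step 1. Splitting the boundary

Let $H$ denote either $h_N$ or $\tilde h_N$. By Lemma 3, $H+H''\asymp1$ and $\|H\|_{H^s}\lesssim1+N^{s-A}$ for all integers $s\ge 0$. Write $H=h^\flat+\eta$, where $h^\flat$ contains the frequencies of modulus at most $M$. Then
$$\|h^\flat\|_{H^s}\lesssim1+M^{s-A},\qquad \|\eta\|_{H^s}\lesssim M^{s-A}\ \ (s\le A),\qquad \eta=O_N(\varepsilon).$$

Apply §4 to $h^\flat$. Its radius of curvature satisfies $\rho^{(s)}=O_M(M^{s-1})$ for $s\ge1$. The weight bound therefore gives $V_j=O_M(M^{2j-1})$ and $I_j=O(M^{2j-1})$ for $j\ge1$.

Thus, in the rescaled variables $Mx,M\psi,M\omega$, the leading coefficient of the series $x(\psi,\omega)$ has derivative $\asymp1$ and bounded higher derivatives. The other coefficients are bounded with all their derivatives. These properties survive formal inversion and the operator $\operatorname{sech}(\omega\partial_x)$. So $u_0'=O_M(1)$, and $u_j=O_M(M^{2j-1})$ for $j\geq1$.

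For $|\omega|\lesssim1/N$ put $u_\omega=\sum_{j\le K}\omega^{2j}u_j$. Form $\psi,\theta,b$ from $u_\omega$ and $h^\flat$. In the rescaled variables, $\psi'$, $\theta/\omega$, $b/\omega$ and $E_{h^\flat}(u_\omega)$ have bounded derivatives of all orders. Hence, for $\omega>0$,
$$u_\omega'\asymp1,\qquad b\asymp\omega,\qquad E_{h^\flat}(u_\omega)=O_M\big((M\omega)^{2K}\big)=O_M(\varepsilon^3).$$
Write $F_H(u_\omega)=\frac1{2\pi}\int H\,(\sin\theta/\psi')\,d\psi$ and expand the weight in $\omega$ at fixed $\psi$. This gives a polynomial $Y$ of degree at most $2K$ with
$$F_H(u_\omega)=Y(\omega)+O(\varepsilon^3).$$

Each $u_j$ involves a number of derivatives of $\rho$ depending only on $j$, and $\rho^{(s)}=O_M(1)$ for $s\le A-3$. Terms with large $j$ are controlled by $(M\omega)^{2j}\lesssim N^{-j/2}$. So, for $A$ large in terms of $d$,
$$\text{all $(x,\omega)$-derivatives of $u_\omega(x)-x$ of order at most $4d+10$ are $O_M(1)$.}\tag{10}$$

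Finally set
$$G_\omega=\eta(\psi)\frac{\sin\theta}\omega,\qquad B(\omega)=\langle\omega/b\rangle,\qquad \Pi_nG=\sum_{l\ne0}G[ln]e^{ilnx}.$$

### Step 2. Reading resonant Fourier coefficients from $L$

Let $p\le p_0$, $N/2\le n\le N^2$ and $\gcd(p,n)=1$. Put $\omega_j=\pi p/n+j\pi\sqrt2\,n^{-5}$. Since $\operatorname{dist}(l\sqrt2,\mathbb Z)\ge1/(4l)$ for $l\ge1$, the points $\omega_1,\dots,\omega_K$ lie in $\mathcal D$ when $N$ is large. We claim that
$$\sum_{j=1}^K(-1)^{j-1}\binom Kj(\omega_j-\omega_0)^2L_H(\omega_j)=\omega_0B(\omega_0)\sum_{l\ge1}\big|G_{\omega_0}[ln]\big|^2+O(N^C\varepsilon^3),\tag{11}$$
$$L_H(\omega_0)=Y(\omega_0)+\omega_0\max\Pi_nG_{\omega_0}+O(N^C\varepsilon^2).\tag{12}$$

*Proof of (11).* At $\omega=\omega_j$, $j\ge1$, the inverse of $S$ maps mean-zero functions in $O_N(1)$ to $O_N(N^C)$. Solve $S(bSy+r)=0$ with $y=O_N(N^C\varepsilon)$, and put $u^*=u_\omega+u_\omega'y$. By (2), (3) and Taylor's formula,
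$$E_H(u^*)=O_N(N^C\varepsilon^2),\qquad F_H(u^*)=F_H(u_\omega)+\tfrac12Q(\omega)+O(N^C\varepsilon^3).$$
Make one more Newton step, solving $S(bSy)=-(u^*)'E_H(u^*)$ with $b$ formed from $u^*$ and $H$. By (2), this reduces the error $E$ to $O(N^C\varepsilon^4)$, and it changes $F$ by $O(N^C\varepsilon^4)$. Lemma 1 now gives
$$L_H(\omega)=F_H(u_\omega)+\tfrac12Q(\omega)+O(N^C\varepsilon^3).$$

Since $g=O_N(1)$, truncating the series in $r$ to frequencies of modulus at most $N^2$ changes $Q(\omega_j)$ by $O(N^{-\infty})$. After this truncation, every pole of $r$ other than $\omega_0$ is at distance at least $\pi N^{-4}$ from $\omega_0$. So
$$Z(\omega)=(\omega-\omega_0)^2\big(F_H(u_\omega)+\tfrac12Q(\omega)\big)$$
is smooth on $|\omega-\omega_0|\le N^{-4}$. There $|Z^{(K)}|\lesssim N^{C+4K}$: apply Cauchy's estimates to the cotangent factors, and note that each derivative of the other factors costs at most $N^2$. The $K$-th difference of $Z$ with step $\pi\sqrt2\,n^{-5}$ is therefore $O(N^{C-K})$. Thus the left side of (11) is $Z(\omega_0)+O(N^C\varepsilon^3)$.

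As $\omega\to\omega_0$, the function $(\omega-\omega_0)r$ tends to the truncation of $\Pi_ng$. This limit has mean zero and period $2\pi/n$. Since $\omega/b=O_M(1)$, the Fourier coefficients of $1/b$ at nonzero multiples of $n$ are negligible. Hence
$$Z(\omega_0)=\tfrac12\langle1/b\rangle\langle(\Pi_ng)^2\rangle+O(N^{-\infty}),$$
which is (11).

*Proof of (12).* Let $\omega=\omega_0$. Write a configuration of period $n$ and winding number $p$ as $\varphi_j=u_\omega(x_j)$, and put $\delta_j=x_{j+1}-x_j-2\omega$. By Lemma 1, summing over a period,
$$\sum\Gamma_{h^\flat}=nF_{h^\flat}(u_\omega)-\sum R_j+O(n\varepsilon^3).$$
We have $\partial_1\partial_2\Gamma\gtrsim\omega$ within distance $c\omega$ of the graph of $T$. So $R_j\gtrsim\omega\min(\omega,|\delta_j|)^2\gtrsim\omega^3\delta_j^2$, and $R_j=0$ if $\delta_j=0$.

The function $\Gamma_\eta$ is $O(N\varepsilon)$-Lipschitz. Comparing with the configuration $x_j=x_0+2j\omega$ gives
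$$\sum\Gamma_\eta=n\big(F_\eta(u_\omega)+\Pi_ng(x_0+\omega)\big)+O\Big(N^C\varepsilon\sum|\delta_j|\Big).$$
Add the two formulas, complete the square in each $\delta_j$, and maximize. This proves (12).

### Step 3. Expanding $G_\omega$

Put $f=G_0=a\cdot\eta\circ u_0$. The function $G_\omega$ is even in $\omega$. Taylor's formula in $\omega^2$ gives
$$G_\omega=\sum_{j=0}^d\omega^{2j}f_j+\omega^{2d+2}R_\omega,\qquad f_j=\sum_{s\le j}c_{js}f^{(s)},\qquad c_{jj}=\frac{\alpha^j}{j!}.\tag{13}$$
By (10), the $c_{js}$ and their first $d+2$ derivatives are $O_M(1)$. So $c_{js}[l]=O((1+|l|)^{-d-2})$, and these coefficients are negligible for $|l|\gtrsim N$.

Suppose that $c=O_M(1)$ and that $\phi$ is a diffeomorphism with $\phi'=O_M(1)$ and $\phi'\gtrsim1$. By Step 1 and the chain rule, $c\cdot\eta^{(s)}\circ\phi$ is bounded in $H^{A-s}$. Hence $f_j$ is bounded in $H^{A-j}$, and $R_\omega$ is bounded in $H^{A-d-1}$. For $n\ge N/2$ and $|\omega|\lesssim1/N$ we obtain
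$$G_\omega[n]=\sum_{j=0}^d\omega^{2j}f_j[n]+O(N^{-A-d-1}),\qquad f_j[n]=O(N^{j-A}).\tag{14}$$

### Step 4. Removing higher harmonics

From now on, tildes mark objects belonging to $\tilde h_N$.

For $h_N$ itself, nonstationary phase gives $h^\flat=h+O(N^{-\infty})$ and $f=2N^{-A}\cos Nx+O(N^{-\infty})$ in $C^\infty$. It also gives $G_\omega[n]=O(n^{-\infty})$ for $n\ge1.2N$.

In case (a), formula (11) gives, at the resonances $\omega=\pi p/n$ of Step 2,
$$\tilde B(\omega)\sum_{l\ge1}|\tilde G_\omega[ln]|^2=B(\omega)\sum_{l\ge1}|G_\omega[ln]|^2+O(N^C\varepsilon^3).\tag{15a}$$

In case (b), first use (12) with $p=1$ and $n=j\lceil N^{1+1/(2K)}\rceil$ for $1\le j\le2K+1$. Both maxima are then $O(N^{-\infty})$, because $G$ and $\tilde G$ are $O_N(1)$. So $Y-\tilde Y=O(N^C\varepsilon^2)$ at these $2K+1$ points. Lagrange interpolation extends this bound to $|\omega|\lesssim1/N$, at the cost of a factor $O(N)$. Now (12) gives, at all the resonances of Step 2,
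$$\max\Pi_n\tilde G_\omega=\max\Pi_nG_\omega+O(N^C\varepsilon^2).\tag{15b}$$

The Fourier coefficients of a real mean-zero function are bounded by twice its maximum. So in both cases, by (9),
$$|\tilde G_{\pi/n}[n]|\lesssim N^{-A-d-1}\qquad(1.2N\le n\le N^2).\tag{16}$$

Let $\mu(c)=\sup_{n\ge cN}|\tilde f[n]|$. Then $\mu(1.2)\lesssim N^{-A}$. For fixed $1.2\le c<c'$ and $c'N\le n\le N^2$, the convolution formula for (13) gives
$$|\tilde f_j[n]|\lesssim n^j\mu(c)+O(N^{-\infty}).$$
Frequencies above $N^2$ are negligible. Inserting this bound and (16) into (14), with $\omega=\pi/n$, we get
$$\mu(c')\lesssim N^{-1}\mu(c)+N^{-A-d-1}.$$
After $d+1$ iterations, $\mu(1.5)\lesssim N^{-A-d-1}$.

Now let $n=N+O(1)$ and $\omega=\pi p/n$, with $p\le p_0$ prime to $n$. The same bounds give $\sum_{l\ge2}|\tilde G_\omega[ln]|\lesssim N^{-A-d}$. Therefore (15a) and (15b) both reduce to
$$\tilde B(\omega)\,|\tilde G_\omega[n]|^2=B(\omega)\,|G_\omega[n]|^2+O(N^{-2A-d}),\tag{17}$$
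where in case (b) we replace $B$ and $\tilde B$ by $1$.

### Step 5. Passing to the limit

It suffices to treat a subsequence along which $\tilde\alpha$ converges in $C^2$ to some $\alpha_*$, and along which the limits $\chi(l)=\lim N^A\tilde f[N+l]$ exist for all $l\in\mathbb Z$. The numbers $B(0)$ and $\tilde B(0)$ have a common limit $B_*>0$, equal to $I_0(h)^{-3}$ in case (a).

Use (14) and (17) with $p=1$ and $n=N+l$. This gives $|\chi(0)|=1$, and $\chi(l)=0$ for $l\ne0$. By (13) and dominated convergence,
$$N^{A-j}\tilde f_j[N+m]\longrightarrow\chi(0)\,\frac{(i\alpha_*)^j[m]}{j!}.$$

Take $n=N+m$ and put $t=N\omega^2=p^2\pi^2N/n^2$. By (10), $\tilde B$ is a function of $\omega^2=t/N$ with bounded derivatives up to order $d$. So (14) gives
$$N^{2A}\tilde B(\omega)|\tilde G_\omega[n]|^2=\sum_{j<d}\tilde e_j\,t^j+O(N^{-d}),$$
with $\tilde e_j$ independent of $p$. Moreover $\tilde e_k$ tends to $B_*$ times the coefficient of $t^k$ in $|e^{it\alpha_*}[m]|^2$. Since $\tilde\eta\to0$ in $C^4$, this limit is $B_*\lim J_{k,m}(\tilde h_N)$. In the same way, $e_k\to B_*J_{k,m}(h)$.

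For large $N$, each of our $d$ primes divides $2N+1$. So $2n\equiv2m-1\not\equiv0$ modulo that prime, and (17) applies to it. Inverting the Vandermonde matrix of the $d$ values $p^2$ gives $\tilde e_k-e_k=O(N^{k-d})\to0$. ∎

**Corollary 5.** *For $h$ in a residual set, either hypothesis of Theorem D implies that $h$ and $\tilde h$ have the same invariants $I_j$ and $J_{k,m}$.*

*Proof.* The set of $h$ such that $|J_{k,m}(\tilde h)-J_{k,m}(h)|<\epsilon$ for all $\tilde h\sim h$ is open, by the openness principle. By Proposition 4 it contains $h_N$ for large $N$. It is dense, because $h_N\to h$ in $C^{A-1}$ and $A$ is arbitrarily large. Intersect these sets over $k,m,n_0$ and rational $\epsilon,\delta$. ∎

## 6. Recovering the table

**Lemma 6.** *For $h$ in a residual set, every $\tilde h$ with the same $I_j$ and $J_{k,m}$ satisfies $\tilde\alpha'(x)=\alpha'(\pm x+x_0)$ for some sign and some $x_0$.*

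*Proof.* Put $U=\alpha'$. Apply the openness principle to $\min_{\pm,x_0}\|\tilde U-U(\pm\,\cdot+x_0)\|_\infty$. It then suffices to prove the conclusion for a dense set of $h$. We use the analytic $h$ for which $U$ attains its maximum at a single, nondegenerate point.

*These $h$ are dense.* The condition on the maximum is open. By (7) it is the same condition on $4q''+q$. So it suffices to achieve it by a small smooth perturbation of $q$ that preserves the closing condition $\langle q^{-3/2}e^{i\psi}\rangle=0$.

Let $\psi_*$ be a maximum point of $4q''+q$. Choose $\phi_1,\phi_2$ supported away from $\psi_*$, along which the closing condition has invertible derivative. Let $0\le\zeta\le1$ be a narrow bump with a unique, nondegenerate maximum $\zeta(\psi_*)=1$. The operator $(4\partial^2+1)^{-1}$ maps $L^1$ to $L^\infty$, so $\phi=(4\partial^2+1)^{-1}\zeta$ is as uniformly small as we wish.

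By the implicit function theorem, $q+t\phi+c_1\phi_1+c_2\phi_2$ closes for some $c_i=O(t\|\phi\|_\infty)$. For small $t>0$, the increment of $4q''+q$ has a unique, nondegenerate maximum at $\psi_*$. So does the perturbed function.

*The conclusion holds for these $h$.* We have $J_{2,m}=|\alpha[m]|^2$ for $m\ne0$, so $\tilde\alpha$ is analytic too. Analyticity in $t$ gives $|e^{it\alpha}[m]|=|e^{it\tilde\alpha}[m]|$ for all real $t$. By Parseval's identity, the function
$$\big\langle\exp it\big(\alpha(x+s/2)-\alpha(x-s/2)\big)\big\rangle$$
is the same for both tables. With $t=\xi/s$ and $s\to0$, it equals
$$\langle e^{i\xi U}\rangle+\frac{s^2\xi^2}{24}\langle U'^2e^{i\xi U}\rangle+o(s^2).$$
So the images of $dx$ and of $U'^2dx$ under $U$ are the same for both tables. In particular $\max U=\max\tilde U$, and for $c$ slightly below this value
$$\sum_{U=c}|U'|^{-1}=\sum_{\tilde U=c}|\tilde U'|^{-1},\qquad \sum_{U=c}|U'|=\sum_{\tilde U=c}|\tilde U'| .$$

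The product of the two left sides tends to $4$ as $c\uparrow\max U$. By Cauchy–Schwarz, $\tilde U=c$ has at most two solutions, hence exactly two. The two identities then determine the unordered pair of values of $|\tilde U'|$.

These values are analytic in $c$. So on an interval, $\tilde U$ solves the same autonomous first-order equation as $U(x)$ or $U(-x)$. Uniqueness for this equation and analytic continuation finish the proof. ∎

**Lemma 7.** *For $h$ in a residual set, the only positive $\tilde a\in C^\infty(\mathbb T)$ with $\langle\tilde a\rangle=1$ and $W(\tilde a)=W(a)$ is $a$.*

*Proof.* The map $h\mapsto(I_0,a)$ is a homeomorphism from $\mathcal H$ onto $(0,\infty)\times\mathcal P$, where
$$\mathcal P=\Big\{a>0:\ \langle a\rangle=1,\ \big\langle a^{-2}e^{i\int_0^xa}\big\rangle=0\Big\}.$$
Nowhere analytic functions are residual in $C^\infty$, and $a$ is nowhere analytic whenever $h$ is. So it suffices to show that the nowhere analytic $a\in\mathcal P$ admitting a solution $\tilde a\ne a$ form a meagre set.

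Put $w=\tilde a/a$. The equation $W(\tilde a)=W(a)$ becomes $8(a^2w')'=a^4w(1-w^2)$. Consider the system for $X=(w,z,\xi,\psi,\zeta)\in\mathbb R^4\times\mathbb C$, with $w>0$:
$$w'=\frac z{a^2},\qquad z'=\frac{a^4w(1-w^2)}8,\qquad \xi'=aw,\qquad \psi'=a,\qquad \zeta'=\frac{e^{i\psi}}{a^2}.$$
Start at $X(0)=(w_0,z_0,0,0,0)$. Where the solution exists on $[0,2\pi]$, define
$$\Psi(a,w_0,z_0)=X(2\pi)-(w_0,z_0,2\pi,2\pi,0)\in\mathbb R^6 .$$
The last three real components of $\Psi$ are the equations of $\mathcal P$. A solution $\tilde a\ne a$ gives a zero of $\Psi$ with $(w_0,z_0)\ne(1,0)$.

*Claim: at such a zero, $\partial_a\Psi$ is onto if $a$ is nowhere analytic.*

Suppose not. Write the system as $X'=\mathcal F(X,a)$. By variation of constants, the adjoint equation $\mu'=-(\partial_X\mathcal F)^{T}\mu$ has a nonzero solution with $\mu\cdot\partial_a\mathcal F\equiv0$. This identity reads
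$$4A_3a^6+A_2a^3-2A_1=0,$$
where
$$A_1=\mu_wz+\operatorname{Re}(\bar\mu_\zeta e^{i\psi}),\qquad A_2=\mu_\xi w+\mu_\psi,\qquad A_3=\tfrac18\mu_zw(1-w^2).$$

If $8A_3a^3+A_2\ne0$ somewhere, then near that point $a$ is an analytic function of $(X,\mu)$. The same holds if $8A_3a^3+A_2\equiv0$ and $A_3\ne0$ somewhere. In either case $(X,\mu)$ solves an autonomous analytic system on an interval. Then $a$ is analytic there, which is excluded. Hence $A_1\equiv A_2\equiv A_3\equiv0$.

The pair $(w,z)$ never equals the equilibrium $(1,0)$, so the zeros of $w-1$ are isolated. Thus $\mu_z\equiv0$. The adjoint equation $\mu_z'=-\mu_w/a^2$ gives $\mu_w\equiv0$, and then $\mu_w'=-a\mu_\xi$ gives $\mu_\xi=0$. Finally $A_2\equiv A_1\equiv0$ forces $\mu_\psi$ and the constant $\mu_\zeta$ to vanish. This contradiction proves the claim.

Each zero as in the claim has a neighbourhood $O\times Z$, with $O$ open and $Z$ a closed disc, on which $\partial_a\Psi$ is invertible along six fixed directions. Countably many such neighbourhoods cover these zeros.

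Consider the set of $a\in O\cap\mathcal P$ for which $\Psi(a,\cdot)$ has a zero in $Z$. It is relatively closed. Fix a point of it, and restrict $a$ to the six-dimensional affine space through that point spanned by the chosen directions. There $\mathcal P$ is locally a 3-manifold. The zeros of $\Psi$ form a 2-manifold, whose projection has measure zero in that 3-manifold. So the set has empty interior in $\mathcal P$, and the lemma follows. ∎

## 7. Proofs of the theorems

**Theorem D.** Take $h$ in the three residual sets of Corollary 5 and Lemmas 6 and 7. Then $h$ and $\tilde h$ have the same $I_j$, and (7) gives $W(\tilde a)(x)=W(a)(\pm x+x_0)$. Translating or reflecting the variable $x$ replaces a table by a congruent one, so we may assume $W(\tilde a)=W(a)$. By Lemma 7, $\tilde a=a$. Since $I_0$ also agrees, $\tilde h=h$. ∎

**Theorem B.** The marked length spectrum determines $L_h(\pi p/n)$. Apply Theorem D(b). ∎

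**Theorem A.** The set of $t$ for which $\Omega_t$ is congruent to $\Omega_0$ is closed. On a small closed interval around any such $t$, the domains are tables. By Proposition 2, their functions $L$ agree on some $\mathcal D\cap(0,\delta)$. By Theorem D(a), they are all congruent to $\Omega_0$. So the set is also open, and it equals $[0,1]$. ∎

**Theorem C.** We use two published results.

1. For a residual set of tables, all periodic orbits are nondegenerate, and the singular support of the Dirichlet wave trace in $(0,\infty)$ is the closure $\Sigma$ of the set of their lengths (Petkov–Stoyanov [PS]).
2. For fixed $p$, the lengths of all orbits of period $n$ and winding number $p$ agree up to $O(n^{-\infty})$ (Marvizi–Melrose [MM]).

Let $\mathcal G$ be the intersection of the set in item 1 with the set in Theorem D.

A table in $\mathcal G$ has finitely many orbits of each period. An orbit of bounded length and large period $n$ has a chord of length $O(1/n)$. By Lazutkin's normal form, all its angles are then $O(1/n)$, after a choice of orientation. So its winding number $p$ is bounded.

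Let $\ell$ be the perimeter. By item 2 and §4, the lengths of the orbits of type $(p,n)$ form a cluster of width $O(n^{-\infty})$ with largest element
$$2nL_h(\pi p/n)=p\ell-c\,p^3n^{-2}+O(n^{-4}),\qquad c=\pi^3I_0^3/3 .$$
Thus $\ell$ is the least accumulation point of $\Sigma$. Just below $p\ell$, the set $\Sigma$ consists exactly of these clusters, separated by gaps $\asymp n^{-3}$.

Two isospectral tables in $\mathcal G$ have the same $\Sigma$. So they have the same $\ell$, and for each $p$ their clusters eventually coincide, up to a shift $n\mapsto n+s$. The relation $c\,n^{-2}=\tilde c\,(n+s)^{-2}+O(n^{-4})$ forces $c=\tilde c$ and $s=0$. Comparing largest elements gives hypothesis (b) of Theorem D. ∎
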